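\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calZ}{\mathcal{Z}}

\title[The Ramadanov conjecture for real algebraic domains]{The Ramadanov conjecture for real ellipsoids and nonsingular algebraic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the logarithmic terms of the Bergman kernel and of the Cheng-Yau solution cannot vanish on a real-analytic boundary whose complexification has a fold.
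As an application, we prove the Ramadanov conjecture and its strong forms for all real ellipsoids in all dimensions.
We also show that every obstruction flat domain in $\C^{2}$ with nonsingular algebraic boundary is biholomorphic to the ball, and we prove higher-dimensional versions under explicit transversality conditions.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem in several complex variables is to recognize the ball from boundary invariants.
A bounded strictly pseudoconvex domain $\Omega = \{\rho < 0\}$ in $\C^{N}$, $N \geq 2$, carries two natural candidates.
One is the coefficient $\psi$ in Fefferman's expansion~\cite{F74} of the Bergman kernel,
\begin{equation}\label{eq:Bergman}
	K(z, z) = \varphi \cdot (-\rho)^{-N-1} + \psi \log(-\rho),
	\qquad \varphi, \psi \in C^{\infty}(\overline{\Omega}).
\end{equation}
The other is the obstruction function $\calO$, which vanishes exactly when the Cheng-Yau solution is smooth up to the boundary~\cite{CY80,LM82,G87a}.
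The latter also governs global CR invariants.
It is the first variation of the total $Q'$-curvature~\cite{HMM17}, and it vanishes on the Sasakian $\eta$-Einstein manifolds for which Takeuchi has computed these invariants~\cite{T18,T20}.
We consider the following conditions.
\begin{itemize}
	\item[(B)] $\psi$ vanishes to infinite order along a non-empty open subset of $\partial \Omega$.
	\item[(B$_{0}$)] $\psi$ vanishes on a non-empty open subset of $\partial \Omega$.
	\item[(O)] $\calO$ vanishes on a non-empty open subset of $\partial \Omega$.
\end{itemize}

Ramadanov~\cite{R81} conjectured that the vanishing of $\psi$ to infinite order characterizes the ball; in the current form of the conjecture, the conclusion is that $\partial \Omega$ is spherical.
This is known for $N = 2$ by work of Burns, Graham~\cite{G87b}, and Boutet de Monvel~\cite{BdM88}.
For $N \geq 3$ it fails in general complex manifolds~\cite{EZ10}.
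Curry and Ebenfelt~\cite{CE21} ask whether the boundary value of $\psi$, or of $\calO$, already detects sphericity.
These strong forms coincide when $N = 2$.
In that dimension they have been proved in the presence of a symmetry or an approximate symmetry~\cite{E18,CE21,CE19}, and recently for real ellipsoids by Gregorovi\v{c}, Kossovskiy, Li, and Shi~\cite{GKLS26}.
For $N \geq 3$, Hirachi~\cite{H93} has treated real ellipsoids close to the ball, and has announced a result for general domains close to the ball; see~\cite{CE21}.

This paper gives a method that works in every dimension and needs neither a symmetry nor closeness to the ball.
Our first result settles all three questions for real ellipsoids.
The case $N = 2$ is that of~\cite{GKLS26}.

\begin{theorem}\label{thm:ellipsoid}
	Let $\Omega$ be a real ellipsoid in $\C^{N}$, $N \geq 2$.
	If $\Omega$ satisfies \textup{(B)}, \textup{(B$_{0}$)}, or \textup{(O)}, then it is the image of the ball under a complex affine map.
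\end{theorem}

We next turn to boundaries of arbitrary degree.
Let $\rho(z, \overline{z})$ be a real polynomial of degree $d$ in $z$.
Replacing $\overline{z}$ by an independent variable $w$ and homogenizing in $z$ and $w$ separately, we obtain a hypersurface $W \subset \PP^{N} \times \PP^{N}$ of bidegree $(d, d)$.
We call $\rho$ \emph{nonsingular} if the gradient of the homogenized polynomial vanishes nowhere on $W$.
The \emph{Segre variety} of $w$ is $S_{w} = \{z \in \PP^{N} \mid \rho(z, w) = 0\}$.
We call $\rho$ \emph{nodal} if, among the pairs $(z, w)$ such that $z$ is a singular point of $S_{w}$, those for which it is an ordinary double point are dense.

\begin{theorem}\label{thm:nonsingular}
	Let $\rho$ be a nonsingular real polynomial on $\C^{N}$; if $N \geq 3$, assume also that $\rho$ is nodal.
	Let $\Omega$ be a bounded strictly pseudoconvex component of $\{\rho < 0\}$.
	If $\Omega$ satisfies \textup{(B)} or \textup{(O)}, then there is a rational biholomorphism from $\Omega$ onto the ball.
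\end{theorem}

In particular, the strong Ramadanov conjecture in $\C^{2}$ holds for every domain defined by a nonsingular polynomial.
Circular domains of degree $d \geq 2$ are not covered by Theorem~\ref{thm:nonsingular}, since their complexifications are singular at infinity.
For them we have the following.

\begin{theorem}\label{thm:circular}
	Let $P(z, \overline{z})$ be a real bihomogeneous polynomial of bidegree $(d, d)$ on $\C^{N}$ such that $\Omega = \{P < 1\}$ is bounded and strictly pseudoconvex.
	Assume that, for some $z$, the forms $w \mapsto P_{z_{j}}(z, w)$, $1 \leq j \leq N$, have no common zero other than $0$.
	If $\Omega$ satisfies \textup{(B)} or \textup{(O)}, then $d = 1$.
\end{theorem}

These results come from one principle.
The invariants $\psi$ and $\calO$ continue analytically to the complexification of the boundary, away from the divisor on which the Levi form degenerates.
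A \emph{fold} is a point where this divisor is smooth and transverse to both null spaces of the Levi form; it is \emph{ordinary} if the Levi determinant vanishes there to first order (Definition~\ref{def:fold}).

\begin{theorem}\label{thm:fold}
	Let $\Omega$ be a strictly pseudoconvex domain whose boundary lies in the real locus of an irreducible hypersurface $W$ of $\C^{N} \times \C^{N}$ or $\PP^{N} \times \PP^{N}$.
	If $W$ has a fold, then $\Omega$ satisfies neither \textup{(B)} nor \textup{(O)}.
	If $W$ has an ordinary fold, then $\Omega$ does not satisfy \textup{(B$_{0}$)}.
\end{theorem}

Thus one complex point of $W$, possibly far from the real boundary, forces the logarithmic terms to appear.
Testing an identity at complex singularities is the idea of the Painlev\'{e} test, and the use of the complexified boundary for algebraic domains and ellipsoids goes back to Webster~\cite{W77,W00}.
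We do not prove the Ramadanov conjecture for arbitrary domains, or even for all algebraic ones; Section~\ref{sec:remarks} describes what is left.

The plan is as follows.
Section~\ref{sec:domains} extends $\psi$ and $\calO$ to complex hypersurfaces.
In Section~\ref{sec:folds} we blow up a fold and obtain a tube domain.
Its logarithmic terms are studied in Section~\ref{sec:model}, where Theorem~\ref{thm:fold} is proved.
Section~\ref{sec:algebraic} finds folds on algebraic boundaries and proves Theorems~\ref{thm:ellipsoid}--\ref{thm:circular}.

\medskip
\noindent\emph{Notation.}
We write $z = (z', z_{N})$ and $z' = (z_{1}, z'')$, and similarly for $w$; the variables $z''$ and $w''$ are absent if $N = 2$.
A dot denotes the complex bilinear product.

\section{Strictly pseudoconvex domains}\label{sec:domains}

\subsection{The logarithmic terms}

For a function $\rho$ of $z$ and $w = \overline{z}$, set
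\[
	\calJ[\rho] = - \det \begin{pmatrix} \rho & \rho_{w_{k}} \\ \rho_{z_{j}} & \rho_{z_{j} w_{k}} \end{pmatrix}.
\]
If $u = - \log(-\rho)$, then $\det(u_{z_{j} w_{k}}) = e^{(N+1) u} \calJ[\rho]$.
Starting from a defining function $\rho$, Fefferman's iteration~\cite{F76}
\begin{equation}\label{eq:iteration}
	\varrho_{1} = \calJ[\rho]^{-1/(N+1)} \rho,
	\qquad
	\varrho_{j} = \varrho_{j-1} \Bigl(1 + \frac{1 - \calJ[\varrho_{j-1}]}{j (N + 2 - j)}\Bigr)
	\quad (2 \leq j \leq N + 1)
\end{equation}
produces $\varrho = \varrho_{N+1}$ with $\calJ[\varrho] = 1 + \calO \varrho^{N+1}$.
The boundary value of $\calO$ is the obstruction function.

We use the following known facts.
\begin{itemize}
	\item The expansion \eqref{eq:Bergman} holds near any smooth strictly pseudoconvex boundary point of any pseudoconvex domain, bounded or not. The Taylor series of $\psi$ at that point depends only on the germ of the boundary~\cite{F74,En01,HL23}.
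	\item Under a local biholomorphism $f$, both $\psi$ and $\calO$ are pulled back and multiplied by $|\det df|^{2}$.
	\item Give $z', w'$ weight $1$ and $z_{N}, w_{N}$ weight $2$, and call $\rho$ \emph{normalized} if
	\[
		\rho = z' \cdot w' - z_{N} - w_{N} + (\text{terms of weight} \geq 3).
	\]
	For real normalized $\rho$, the number $\calO(0)$ and each Taylor coefficient of $\psi$ at $0$ are universal polynomials in the Taylor coefficients of $\rho$~\cite{F79,G87b}.
\end{itemize}

\subsection{Complexification}

Let $\mathcal{R}$ be the set of holomorphic germs $\rho(z, w)$ at the origin with $\rho(0) = 0$ and $\calJ[\rho](0) \neq 0$.
No reality condition is imposed.
Let $\mathcal{G}$ be the group of triples $(f, g, u)$, where $f$ and $g$ are germs of biholomorphisms of $(\C^{N}, 0)$ and $u(z, w)$ is a unit.
It acts on $\mathcal{R}$ by $\rho \mapsto u \cdot \rho \circ (f, g)$.

\begin{lemma}\label{lem:complexification}
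	One can attach to each $\rho \in \mathcal{R}$ a number $\calO[\rho]$ and a formal power series $\psi[\rho](z, w)$ with the following properties.
	\begin{enumerate}
		\item They agree with $\calO(0)$ and the Taylor series of $\psi$ if $\rho$ is real and $\{\rho < 0\}$ is strictly pseudoconvex.
		\item The number $\calO[\rho]$ and each coefficient of $\psi[\rho]$ are holomorphic functions of a finite jet of $\rho$.
		\item Under $(f, g, u) \in \mathcal{G}$, they are pulled back and multiplied by $\det df \det dg$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	For normalized $\rho$, define them by the universal polynomials above.
	Compare terms of weight at most $2$.
	An element $(f, g, u)$ takes one normalized germ to another if and only if, for some $\lambda \in \C^{\ast}$,
	\[
		f_{N} \equiv \lambda z_{N}, \qquad g_{N} \equiv \lambda w_{N} \quad \text{modulo weight } 3, \qquad u(0) = \lambda^{-1},
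	\]
	and the matrices $\partial f' / \partial z'$ and $\partial g' / \partial w'$ at $0$ multiply the pairing $z' \cdot w'$ by $\lambda$.
	These conditions do not involve the germ, and they define a subgroup $\mathcal{H}$.
	At each jet level, $\mathcal{H}$ is a connected algebraic group, so its real elements are Zariski dense.
	The law (3) is an algebraic identity that holds for real normalized germs and real elements of $\mathcal{H}$.
	Hence it holds for all normalized germs and all of $\mathcal{H}$.

	Every $\rho \in \mathcal{R}$ can be normalized by an element of $\mathcal{G}$ that depends holomorphically on the $2$-jet of $\rho$, locally in that jet.
	We may therefore use (3) to define $\calO[\rho]$ and $\psi[\rho]$ in general.
\end{proof}

Let $W$ be a complex hypersurface with local reduced equation $\rho(z, w) = 0$, and let $W' \subset W$ be the set where $\calJ[\rho] \neq 0$.
We say that $W$ \emph{satisfies} (O), (B$_{0}$), or (B) if $\calO[\rho]$, $\psi[\rho](0)$, or $\psi[\rho]$, respectively, vanishes for the germ of $\rho$ at every point of $W'$.
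By Lemma~\ref{lem:complexification}(3), this is independent of the equation and of separate changes of the coordinates $z$ and $w$.

\begin{lemma}\label{lem:continuation}
	In the setting of Theorem~\ref{thm:fold}, if $\Omega$ satisfies one of the three conditions, then so does $W$.
\end{lemma}

\begin{proof}
	Since $W$ is irreducible, $W'$ is a connected complex manifold.
	It contains a dense open part of $\partial \Omega$ as a maximally totally real submanifold.
	Now apply Lemma~\ref{lem:complexification}(1), (2) and the identity theorem.
\end{proof}

\section{Folds}\label{sec:folds}

Suppose that $d_{z} \rho \neq 0$ and $d_{w} \rho \neq 0$ at $p \in W$.
The \emph{Levi form} at $p$ is the bilinear pairing between $\ker d_{z} \rho$ and $\ker d_{w} \rho$ given by $(\rho_{z_{j} w_{k}})$.
It is degenerate exactly when $\calJ[\rho](p) = 0$.
Its two null spaces are subspaces of $T_{p} W$, and they are the kernels of the differentials of the \emph{Legendre maps}
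\[
	\Lambda_{1}(z, w) = (z, [d_{z} \rho]), \qquad \Lambda_{2}(z, w) = (w, [d_{w} \rho]).
\]

\begin{definition}\label{def:fold}
	Such a point $p$ is a \emph{fold} if $\calZ = \{\calJ[\rho] = 0\} \cap W$ is a smooth hypersurface of $W$ through $p$, and both null spaces meet $T_{p} \calZ$ trivially.
	Its \emph{order} $m \geq 1$ is the order of vanishing of $\calJ[\rho]|_{W}$ along $\calZ$.
	The fold is \emph{ordinary} if $m = 1$.
\end{definition}

At a fold, both null spaces are lines.
Since a generically finite holomorphic map is an immersion at a general point, we have the following criterion.

\begin{lemma}\label{lem:criterion}
	Let $\calZ$ be a component of $\{\calJ[\rho] = 0\} \cap W$ on which $\Lambda_{1}$ and $\Lambda_{2}$ are generically defined and generically finite.
	Then a general point of $\calZ$ is a fold. \qed
\end{lemma}

For an integer $q \geq 3$, let $W_{q}$ be the hypersurface
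\[
	z_{N} + w_{N} = \frac{1}{q} (z_{1} + w_{1})^{q} + \frac{1}{2} (z'' + w'') \cdot (z'' + w'').
\]

\begin{proposition}\label{prop:blow-up}
	If $W$ has a fold of order $m$ and satisfies one of \textup{(O)}, \textup{(B$_{0}$)}, \textup{(B)}, then $W_{m+2}$ satisfies the same condition.
\end{proposition}

\begin{proof}
	Place the fold at the origin.
	Choose coordinates in which $\{\rho(z, 0) = 0\} = \{z_{N} = 0\}$ and $\{\rho(0, w) = 0\} = \{w_{N} = 0\}$.
	Solving for $w_{N}$ and rescaling $z_{N}$, we may assume that
	\[
		\rho = F(z', w') + z_{N} F_{1}(z, w') - z_{N} - w_{N},
	\]
	where $F_{1}(0) = 0$ and $F(z', 0) = F(0, w') = 0$.
	After linear changes of $z'$ and $w'$, the quadratic part of $F$ is $z'' \cdot w''$.
	Next take $F_{w''}(z', 0)$ and $F_{z''}(0, w')$ as new coordinates $z''$ and $w''$.
	Then
	\[
		F = z'' \cdot w'' + f(z_{1}, w_{1}) + z'' \cdot a(z_{1}, w_{1}) + w'' \cdot b(z_{1}, w_{1}) + R.
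	\]
	Here $f$, $a$, and $b$ are divisible by $z_{1} w_{1}$, and $f$ vanishes to order at least $3$.
	Each monomial of $R$ has degree at least $2$ in $(z'', w'')$ and total degree at least $3$.
	Set
	\[
		\mu = \min \{\operatorname{ord} f, \ 2 \operatorname{ord} a, \ 2 \operatorname{ord} b, \ m + 2\} \geq 3.
	\]
	Give $z_{1}, w_{1}$ weight $1$, give $z'', w''$ weight $\mu / 2$, and give $z_{N}, w_{N}$ weight $\mu$.
	Let $D_{\delta}$, $\delta > 0$, be the corresponding dilations.
	As $\delta \to 0$, the function $\rho_{\delta} = \delta^{-\mu} \rho \circ D_{\delta}$ converges locally uniformly to
	\[
		\rho_{0} = z'' \cdot w'' + f_{0} + z'' \cdot a_{0} + w'' \cdot b_{0} - z_{N} - w_{N},
	\]
	where $f_{0}$, $a_{0}$, $b_{0}$ are the parts of $f$, $a$, $b$ of degree $\mu$, $\mu/2$, $\mu/2$.

	We compute $\calJ[\rho_{0}]$ on $\{\rho_{0} = 0\}$ in two ways.
	A direct calculation gives
	\begin{equation}\label{eq:limit-Levi}
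		\calJ[\rho_{0}] = (f_{0})_{z_{1} w_{1}} + z'' \cdot (a_{0})_{z_{1} w_{1}} + w'' \cdot (b_{0})_{z_{1} w_{1}} - (a_{0})_{w_{1}} \cdot (b_{0})_{z_{1}}.
	\end{equation}
	On the other hand, $\calJ[\rho_{\delta}] = \delta^{2 - \mu} \calJ[\rho] \circ D_{\delta}$.
	In the coordinates $(z, w')$ on $W$, the function $\calJ[\rho]$ is a unit times the $m$-th power of a defining function of $\calZ$.
	The null lines are spanned by $\partial / \partial z_{1}$ and $\partial / \partial w_{1}$.
	So this defining function equals $\alpha z_{1} + \beta w_{1}$, with $\alpha \beta \neq 0$, up to terms of weight greater than $1$.
	It follows that \eqref{eq:limit-Levi} is zero if $\mu < m + 2$, and is a non-zero multiple of $(\alpha z_{1} + \beta w_{1})^{m}$ if $\mu = m + 2$.

	In either case $a_{0} = b_{0} = 0$, because they are divisible by $z_{1} w_{1}$.
	If $\mu < m + 2$, then $f_{0} = 0$ as well, contrary to the definition of $\mu$.
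	Hence $\mu = m + 2$, and $f_{0}$ is a non-zero multiple of $(\alpha z_{1} + \beta w_{1})^{m+2}$ up to pure powers of $z_{1}$ and $w_{1}$.
	Rescaling $z_{1}, w_{1}$ and absorbing pure terms into $z_{N}, w_{N}$ turns $\{\rho_{0} = 0\}$ into $W_{m+2}$.

	Each $\{\rho_{\delta} = 0\}$ satisfies the given condition.
	Every Levi nondegenerate point of $\{\rho_{0} = 0\}$ is a limit of such points of $\{\rho_{\delta} = 0\}$, and the jets converge.
	Lemma~\ref{lem:complexification}(2) completes the proof.
\end{proof}

\section{Logarithmic terms of the model tubes}\label{sec:model}

Fix $q \geq 3$.
Put $t = z_{1} + \overline{z}_{1}$, $y = z'' + \overline{z}''$, and $\sigma = z_{N} + \overline{z}_{N} - |y|^{2} / 2$.
The tube
\[
	\Omega_{q} = \{\sigma > |t|^{q} / q\}
\]
is convex.
Where $t > 0$, its boundary is strictly pseudoconvex and has complexification $W_{q}$.

\subsection{The obstruction function}

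\begin{proposition}\label{prop:model-O}
	The hypersurface $W_{q}$ does not satisfy \textup{(O)}.
\end{proposition}

\begin{proof}
	Work in $t > 0$.
	If $u$ is a function of $t$ and $\sigma$, then
	\[
		\det(u_{z_{j} \overline{z}_{k}}) = (- u_{\sigma})^{N-2} (u_{tt} u_{\sigma \sigma} - u_{t \sigma}^{2}).
	\]
	Hence \eqref{eq:iteration}, started from $t^{q} / q - \sigma$, gives a function $\varrho(t, \sigma)$.
	Suppose that $\calO = 0$, so that $\calJ[\varrho] = 1 + O(\varrho^{N+2})$.

	Set $u = - \log(-\varrho)$ and make a partial Legendre transformation:
	\[
		\varepsilon = - 1 / u_{\sigma} = \varrho / \varrho_{\sigma},
		\qquad
		\Phi = \sigma + \varepsilon (u + \log \varepsilon - 1).
	\]
	The pair $(t, \varepsilon)$ is a coordinate system up to the boundary $\varepsilon = 0$.
	The function $\Phi(t, \varepsilon)$ is smooth there, and $\Phi(t, 0) = t^{q} / q$.
	Since $d \Phi = (u + \log \varepsilon) \, d \varepsilon + \varepsilon u_{t} \, dt$, we obtain
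	\[
		u = \Phi_{\varepsilon} - \log \varepsilon,
		\qquad
		u_{\sigma \sigma} = \frac{1}{\varepsilon^{2} (1 - \varepsilon \Phi_{\varepsilon \varepsilon})},
		\qquad
		u_{tt} - \frac{u_{t \sigma}^{2}}{u_{\sigma \sigma}} = \frac{\Phi_{tt}}{\varepsilon}.
	\]
	With $E = e^{(N+1) \Phi_{\varepsilon}}$, the equation for $\varrho$ becomes
	\[
		\Phi_{tt} = E - \frac{\varepsilon}{N + 1} E_{\varepsilon} + O(\varepsilon^{N+2}).
	\]
	Write $\Phi \sim \sum_{j \geq 0} \Phi_{j} \varepsilon^{j}$ and $E \sim E_{0} (1 + \sum_{j \geq 1} e_{j} \varepsilon^{j})$.
	Then $E_{0} = (q - 1) t^{q-2}$ and
	\begin{equation}\label{eq:recursion}
		\Phi_{j}'' = \Bigl(1 - \frac{j}{N + 1}\Bigr) E_{0} e_{j} \qquad (1 \leq j \leq N + 1).
	\end{equation}
	By the definition of $E$, we have $(N + 1) \Phi_{1} = \log E_{0}$.
	For $j \geq 1$, the function $(N + 1)(j + 1) \Phi_{j+1}$ is the coefficient of $\varepsilon^{j}$ in $\log(1 + \sum e_{i} \varepsilon^{i})$.

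	We claim that $\Phi_{j}''$ is a negative multiple of $t^{-(j-1) q - 2}$ for $1 \leq j \leq N + 1$.
	This holds for $j = 1$ because $q > 2$.
	Suppose that it holds up to some $j \leq N$.
	By \eqref{eq:recursion}, $e_{i}$ is a negative multiple of $t^{-iq}$ for $i \leq j$.
	All Taylor coefficients of $\log(1 - x)$ of positive degree are negative, so $\Phi_{j+1}$ is a negative multiple of $t^{-jq}$.
	This proves the claim.
	However, \eqref{eq:recursion} gives $\Phi_{N+1}'' = 0$, a contradiction.
\end{proof}

\subsection{The Bergman kernel}

Define
\[
	c(\xi) = \int_{\mathbb{R}} e^{\xi t - |t|^{q} / q} \, dt,
	\qquad
	b(t) = e^{- |t|^{q} / q} \int_{\mathbb{R}} \frac{e^{\xi t}}{c(\xi)} \, d \xi.
\]
By Plancherel's theorem, the Bergman kernel of a convex tube $\{z + \overline{z} \in D\}$ is a constant multiple of
\[
	\int_{\mathbb{R}^{N}} e^{\zeta \cdot (z + \overline{z})} \Bigl(\int_{D} e^{\zeta \cdot x} \, dx\Bigr)^{-1} d \zeta;
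\]
see~\cite{S88}.
For $\Omega_{q}$, put $\zeta_{N} = - k$ and evaluate the Gaussian integrals in $\zeta''$.
With $r = \sigma - |t|^{q} / q$ and a constant $C > 0$, we get
\[
	K(z, z) = C \int_{0}^{\infty} k^{N - 1 + 2/q} \, e^{- k r} \, b(k^{1/q} t) \, dk.
\]

Let $\kappa = \xi^{q/(q-1)}$ and $h = (1 - 1/q) \kappa$.
By Laplace's method, $c$ and $b$ have asymptotic expansions at $+ \infty$ of the form
\[
	\hat{c} = e^{h} \kappa^{1/q - 1/2} \sum_{j \geq 0} a_{j} \kappa^{-j},
	\qquad
	\hat{b} = \sum_{j \geq 0} \beta_{j} t^{q - 2 - q j},
	\qquad a_{0}, \beta_{0} > 0.
\]
Integration by parts gives
\begin{equation}\label{eq:Airy}
	\hat{c}^{(q-1)} = \xi \hat{c}.
\end{equation}
For an integer $l \geq 0$, the integral $\int_{1}^{\infty} k^{-l-1} e^{-kr} dk$ equals $(-1)^{l+1} r^{l} (\log r) / l!$ plus a smooth function.
Hence, for $t > 0$,
\begin{equation}\label{eq:model-psi}
	\psi \sim C \sum_{l \geq 0} \frac{(-1)^{l+1}}{l!} \beta_{N+1+l} \, t^{q - 2 - q (N + 1 + l)} \, r^{l}.
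\end{equation}

To study the $\beta_{j}$, we use a formal Laplace transform
\[
	\calT \colon e^{-h} \C((\xi^{-1/(2q-2)})) \longrightarrow e^{t^{q}/q} \C((t^{-1/2})).
\]
It is defined termwise: $\calT(e^{-h} \xi^{\gamma})$ is the asymptotic expansion of $\int_{1}^{\infty} e^{\xi t - h} \xi^{\gamma} d \xi$.
This has the form
\begin{equation}\label{eq:Laplace}
	e^{t^{q}/q} \, t^{(q-1) \gamma + (q-2)/2} \sum_{k \geq 0} Q_{k}(\gamma) t^{-qk},
\end{equation}
where the $Q_{k}$ are polynomials and $Q_{0}$ is a positive constant.
Thus $\calT$ is bijective, and
\begin{equation}\label{eq:intertwine}
	\calT(\xi v) = (\calT v)', \qquad \calT(v') = - t \calT v, \qquad \calT(1 / \hat{c}) = e^{t^{q}/q} \hat{b}.
\end{equation}

\begin{proposition}\label{prop:model-B}
	Infinitely many $\beta_{j}$ are non-zero.
	In particular, $W_{q}$ does not satisfy \textup{(B)}.
\end{proposition}

\begin{proof}
	Otherwise $\hat{b}$ is a non-zero Laurent polynomial.
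	Then $e^{t^{q}/q} \hat{b}$ satisfies a non-trivial linear differential equation with polynomial coefficients.
	By \eqref{eq:intertwine}, so does $1 / \hat{c}$, and by \eqref{eq:Airy}, so does $\hat{c}$.

	We use the following theorem of Harris and Sibuya~\cite{HS85}.
	If $v \neq 0$ lies in a differential field extension of $\C(\xi)$, and both $v$ and $1/v$ satisfy non-trivial homogeneous linear differential equations over $\C(\xi)$, then $v'/v$ is algebraic over $\C(\xi)$.
	It follows that the Puiseux series $\hat{c}' / \hat{c}$ converges.
	Hence $\sum a_{j} \kappa^{-j}$ converges for large $\kappa$.

	Let $g(x) = x^{q}/q - x + 1 - 1/q$.
	For small $s > 0$, let $x_{-}(s) < x_{+}(s)$ be the roots of $g(x) = s$ near $1$.
	Then $x_{+} - x_{-} = \sqrt{s} \, G(s)$, where $G(s) = \sum \gamma_{j} s^{j}$ is holomorphic near $0$ and $\gamma_{0} > 0$.
	The substitution $t = \kappa^{1/q} x$ in $c(\xi)$ and Watson's lemma give $a_{j} = \gamma_{j} \Gamma(j + 3/2)$.
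	So $G$ is entire.
	By analytic continuation, $\sqrt{s} \, G(s)$ is always a difference of two roots of $g(x) = s$.
	Therefore $G(s) = O(|s|^{1/q - 1/2})$ at infinity.
	Since $q > 2$, Liouville's theorem gives $G = 0$, a contradiction.
	The last assertion follows from \eqref{eq:model-psi}.
\end{proof}

For an ordinary fold we can determine every sign.
In this case $\hat{c}$ is an Airy series.
Transforms of reciprocals of Airy functions also occur in Groeneboom's work~\cite{Gr89}, which suggested the use of the logarithmic derivative below.

\begin{proposition}\label{prop:model-B0}
	If $q = 3$, then $\beta_{j} < 0$ for all $j \geq 1$.
	In particular, $W_{3}$ does not satisfy \textup{(B$_{0}$)}.
\end{proposition}

\begin{proof}
	Define $v$ by $\calT v = e^{t^{3}/3}$.
	By \eqref{eq:intertwine}, $v'' = \xi v$.
	Hence the Wronskian $\hat{c}' v - \hat{c} v'$ is constant, and its leading term shows that this constant $C_{1}$ is positive.
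	With $\nu = \hat{c}' / \hat{c}$, we have $C_{1} / \hat{c} = \nu v - v'$, and so
	\begin{equation}\label{eq:Wronskian}
		C_{1} \hat{b} = t + e^{- t^{3}/3} \calT(\nu v).
	\end{equation}
	Write $\nu = \xi^{1/2} - \nu_{+}$ with $\nu_{+} = \sum_{j \geq 1} n_{j} \xi^{(1 - 3j)/2}$.
	The Riccati equation $\nu' + \nu^{2} = \xi$ reads
	\[
		2 \xi^{1/2} \nu_{+} = \tfrac{1}{2} \xi^{-1/2} - \nu_{+}' + \nu_{+}^{2}.
	\]
	By induction, $n_{j} > 0$ for all $j \geq 1$.

	For $\alpha \in \frac{1}{2} \mathbb{Z}$, it follows from \eqref{eq:Laplace} that
	\[
		\calT(\xi^{-\alpha} v) = e^{t^{3}/3} \sum_{k \geq 0} p_{k}(\alpha) t^{- 2 \alpha - 3k},
	\]
	where the $p_{k}$ are polynomials and $p_{0} = 1$.
	If $\alpha$ is a positive integer, this series is the formal $\alpha$-fold primitive of $e^{t^{3}/3}$.
	It is therefore the expansion of
	\[
		\int_{0}^{t} \frac{(t - x)^{\alpha - 1}}{(\alpha - 1)!} e^{x^{3}/3} dx
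		= e^{t^{3}/3} \frac{t^{\alpha}}{\alpha!} \int_{0}^{1/3} e^{- t^{3} s} \, d \bigl(Y(s)^{\alpha}\bigr),
	\]
	where $Y(s) = 1 - (1 - 3s)^{1/3}$.
	Observe that
	\[
		\frac{s}{Y(s)} = \frac{1 + (1 - 3s)^{1/3} + (1 - 3s)^{2/3}}{3} = 1 - \Pi(s),
	\]
	where $\Pi(0) = 0$ and $\Pi$ has non-negative Taylor coefficients.
	Watson's lemma yields
	\[
		p_{k}(\alpha) = (\alpha + 1) \cdots (\alpha + k) \times \bigl(\text{coefficient of $s^{k}$ in $(1 - \Pi)^{-\alpha}$}\bigr).
	\]
	Both sides are polynomials in $\alpha$, so this holds for all $\alpha$.
	Thus $p_{k}(\alpha) \geq 0$ for $\alpha > 0$, and $p_{k}(-1/2) \leq 0$ for $k \geq 1$.
	By \eqref{eq:Wronskian}, for $j \geq 1$,
	\[
		C_{1} \beta_{j} = p_{j}(-1/2) - \sum_{i=1}^{j} n_{i} \, p_{j-i}\Bigl(\frac{3i - 1}{2}\Bigr) \leq - n_{j} < 0.
	\]
	In particular $\beta_{N+1} \neq 0$, and \eqref{eq:model-psi} gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fold}]
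	Suppose that $W$ has a fold of order $m$.
	By Lemma~\ref{lem:continuation} and Proposition~\ref{prop:blow-up}, any of the three conditions passes from $\Omega$ to $W_{m+2}$.
	Propositions~\ref{prop:model-O} and~\ref{prop:model-B} exclude (O) and (B).
	Proposition~\ref{prop:model-B0} excludes (B$_{0}$) when $m = 1$.
\end{proof}

\section{Folds on algebraic boundaries}\label{sec:algebraic}

\subsection{Real ellipsoids}

\begin{proof}[Proof of Theorem~\ref{thm:ellipsoid}]
	After a complex affine change of coordinates~\cite{W77}, the complexified boundary $W$ is the smooth quadric
	\[
		\rho = \sum_{j} \Bigl(z_{j} w_{j} + \frac{A_{j}}{2} (z_{j}^{2} + w_{j}^{2})\Bigr) - 1 = 0,
		\qquad 0 \leq A_{j} < 1.
	\]
	Since (B) implies (B$_{0}$), it suffices to find an ordinary fold when some $A_{j}$ is non-zero.

	The functions $\xi_{j} = \rho_{z_{j}} = w_{j} + A_{j} z_{j}$ and $\eta_{j} = \rho_{w_{j}} = z_{j} + A_{j} w_{j}$ are linear coordinates on $\C^{2N}$.
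	In terms of them,
	\[
		\rho + 1 = \sum_{j} \frac{2 \xi_{j} \eta_{j} - A_{j} (\xi_{j}^{2} + \eta_{j}^{2})}{2 (1 - A_{j}^{2})},
		\qquad
		\calJ[\rho]|_{W} = \xi \cdot \eta.
	\]
	The cone $\{\xi \cdot \eta = 0\}$ is irreducible.
	None of the quadratic forms $\rho + 1$, $\sum A_{j} \xi_{j}^{2}$, and $\sum A_{j} \eta_{j}^{2}$ is a multiple of $\xi \cdot \eta$.
	So the cone contains a point where all three are non-zero, and by scaling we may take this point on $W$.

	At this point the null spaces are spanned by $\eta \cdot \partial_{z}$ and $\xi \cdot \partial_{w}$.
	The derivatives of $\xi \cdot \eta$ in these directions are $\sum A_{j} \eta_{j}^{2}$ and $\sum A_{j} \xi_{j}^{2}$.
	Both are non-zero, so the point is an ordinary fold.
\end{proof}

\subsection{Circular domains}

\begin{proof}[Proof of Theorem~\ref{thm:circular}]
	For $z$ in a Zariski open set, $\phi_{z}(w) = [d_{z} P(z, w)]$ is a finite endomorphism of $\PP^{N-1}$.
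	Its ramification divisor is cut out by $D = \det(P_{z_{j} w_{k}})$.
	By reality, the same holds with $z$ and $w$ exchanged.

	Since $P(z, \overline{z}) > 0$ for $z \neq 0$, no factor of $P$ depends on $z$ alone or on $w$ alone.
	The polynomial $P$ is also square-free, since $d_{z} P$ would vanish along a repeated factor.
	In particular, $W = \{P = 1\}$ is irreducible.
	Euler's identity gives $\calJ[P - 1] = D$ on $W$, and shows that $d_{z} P$ and $d_{w} P$ do not vanish on $W$.

	For general $z$, the divisor $\{P(z, \cdot) = 0\}$ is reduced, and it is the pullback of a hyperplane by $\phi_{z}$.
	So $\phi_{z}$ is unramified at a general point of each of its components.
	Hence $D$ and $P$ are coprime.
	Strict pseudoconvexity gives $D(z, \overline{z}) \neq 0$ for $z \neq 0$.
	Thus no factor of $D$ depends on $z$ alone or on $w$ alone.

	Suppose that $d \geq 2$.
	Then $D$ has an irreducible factor $D_{1}$, which involves both $z$ and $w$ and does not divide $P$.
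	By bihomogeneity, $\{D_{1} = 0\} \cap W$ has a component $\calZ$ that dominates both factors $\C^{N}$.
	For general $z$, the projection $\{w \mid P(z, w) = 1\} \to \PP^{N-1}$ and the map $\phi_{z}$ have finite fibers.
	Hence $\Lambda_{1}$ is generically finite on $\calZ$, and so is $\Lambda_{2}$ by symmetry.
	Lemma~\ref{lem:criterion} gives a fold, which contradicts Theorem~\ref{thm:fold}.
\end{proof}

\subsection{Nonsingular algebraic domains}

Let $\rho$ be as in Theorem~\ref{thm:nonsingular}, written in homogeneous coordinates.
Then $W$ is smooth and irreducible.
Let $\pi_{1}$ and $\pi_{2}$ be its projections to the $z$- and $w$-spaces.
Put
\[
	\Sigma_{1} = \{d_{z} \rho = 0\}, \qquad \Sigma_{2} = \{d_{w} \rho = 0\}.
\]
These are disjoint subsets of $W$, exchanged by the real structure.
By Euler's identity, $J = \det(\rho_{z_{j} w_{k}})_{0 \leq j, k \leq N}$ is a non-zero constant multiple of $\calJ[\rho]$ in each standard affine chart.

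\begin{lemma}\label{lem:divisors}
	We have $\dim \Sigma_{i} \leq N - 1$.
	If $W$ has no fold, then each component of $\{J = 0\} \cap W$ equals $\pi_{1}^{\ast} \Delta$ or $\pi_{2}^{\ast} \Delta$ for an irreducible hypersurface $\Delta \subset \PP^{N}$.
\end{lemma}

\begin{proof}
	The map $\Lambda_{1}$ is defined on all of $\Sigma_{2}$.
	For fixed $z$ it is given by forms of degree $d$ without common zero, so it is finite on $\Sigma_{2}$.
	Along $\Sigma_{2}$ we have $d_{z} \rho = d \rho = 0$ as a differential form.
	Hence $\Lambda_{1}(\Sigma_{2})$ is isotropic for the contact structure of $\PP T^{\ast} \PP^{N}$, and $\dim \Sigma_{2} \leq N - 1$.
	The same holds for $\Sigma_{1}$.

	Consequently $\Sigma_{1}$ misses $\{z\} \times \PP^{N}$ for general $z$, and $\Lambda_{1}$ is finite over a Zariski open set of the $z$-space.
	The same applies to $\Lambda_{2}$.
	By Lemma~\ref{lem:criterion}, a component $\calZ$ of $\{J = 0\} \cap W$ that dominates both factors contains a fold.

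	Suppose, then, that $\calZ$ does not dominate the $w$-space.
	By the Lefschetz theorem, the Picard group of $W$ is freely generated by the two hyperplane classes.
	As $\calZ$ misses a general fiber of $\pi_{2}$, its class is pulled back by $\pi_{2}$.
	The fibers $S_{w}$ are connected hypersurfaces, so $\calZ$ contains every fiber that it meets.
	Thus $\calZ = \pi_{2}^{-1}(\Delta)$ for an irreducible hypersurface $\Delta$.
	The bound on $\dim \Sigma_{1}$ shows that $S_{w}$ has only finitely many singular points for general $w \in \Delta$.
	Hence $\pi_{2}^{\ast} \Delta$ is reduced.
\end{proof}

Let $V$ be the space of forms of degree $d$ in $z$, and regard $\rho(\cdot, w)$ as an element of $V$.
Write
\[
	\rho_{w_{0}}(\cdot, w) \wedge \dots \wedge \rho_{w_{N}}(\cdot, w) = \chi(w) \, G(w) \in {\textstyle \bigwedge^{N+1}} V,
\]
where $\chi$ is a form and the components of $G$ are coprime forms of some degree $e$.
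Where $G(w) \neq 0$, it represents an $(N + 1)$-dimensional subspace $U_{w} \subset V$.
By continuity, $U_{w}$ contains $\rho(\cdot, w)$ and all $\rho_{w_{k}}(\cdot, w)$.
Moreover $J = \chi(w) J_{0}$, where $J_{0}(\cdot, w)$ is the Jacobian determinant of a suitably normalized basis of $U_{w}$.
The degree of $J_{0}$ in $w$ is $e$.

\begin{lemma}\label{lem:vertical}
	The form $J_{0}$ does not vanish identically on $\pi_{2}^{-1}(\Delta)$ for any irreducible hypersurface $\Delta$.
\end{lemma}

\begin{proof}
	Suppose that it does, and take a general point $w^{0} \in \Delta$.
	Then $G(w^{0}) \neq 0$, and $S = S_{w^{0}}$ is reduced with finitely many singular points.
	Choose a basis $\sigma_{0} = \rho(\cdot, w^{0}), \sigma_{1}, \dots, \sigma_{N}$ of $U_{w^{0}}$, and put $\sigma = (\sigma_{1}, \dots, \sigma_{N})$.
	We record three facts.
	\begin{enumerate}
		\item No non-trivial linear combination of $\sigma_{1}, \dots, \sigma_{N}$ vanishes on $S$, since it would be a multiple of $\sigma_{0}$.
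		\item If $z \in S$ and $\sigma(z) = 0$, then $(z, w^{0}) \in \Sigma_{2}$.
		\item Since $J_{0}$ vanishes on $S$, no component of $S$ is mapped dominantly to $\PP^{N-1}$ by $[\sigma]$.
	\end{enumerate}

	Let $N = 2$.
	By (3), each component of $S$ is annihilated by a non-zero combination of $\sigma_{1}$ and $\sigma_{2}$.
	By (1), there are two components annihilated by linearly independent combinations.
	They meet at a point $z$.
	This point is singular on $S$ and satisfies $\sigma(z) = 0$.
	So $(z, w^{0}) \in \Sigma_{1} \cap \Sigma_{2}$, which is impossible.

	Let $N \geq 3$.
	Then $S$ is irreducible.
	By (3), $\sigma$ has a zero $z^{0}$ on $S$, for otherwise $[\sigma]$ would be finite.
	By (2), $(z^{0}, w^{0})$ lies in $\Sigma_{2}$, so $S$ is smooth at $z^{0}$.
	Since $w^{0}$ is general and $\dim \Sigma_{2} \leq N - 1$, the set $\Sigma_{2}$ is near this point the graph of a holomorphic map $z = \zeta(w)$, $w \in \Delta$.
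	Since $\rho$ is nodal, the Hessian $\rho_{ww}$ in affine coordinates is invertible there.
	Differentiating $\rho = 0$ and $\rho_{w} = 0$ along $\Sigma_{2}$ gives
	\[
		\rho_{z} \, d \zeta = 0, \qquad \rho_{wz} \, d \zeta = - \rho_{ww} \, dw \qquad \text{on } T_{w^{0}} \Delta.
	\]
	Hence $d \zeta$ maps $T_{w^{0}} \Delta$ onto $T_{z^{0}} S$, and $\rho_{wz}$ is injective on $T_{z^{0}} S$.
	The $\rho_{w_{k}}(\cdot, w^{0})$ lie in $U_{w^{0}}$, so $d \sigma$ maps $T_{z^{0}} S$ onto a hyperplane $H$ of $\C^{N}$.

	By (3), some irreducible homogeneous polynomial $\gamma$ satisfies $\gamma(\sigma) = 0$ on $S$.
	Taking lowest order terms at $z^{0}$ shows that $\gamma$ vanishes on $H$.
	Thus $\gamma$ is linear, contrary to (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonsingular}]
	By Theorem~\ref{thm:fold}, $W$ has no fold.
	Lemmas~\ref{lem:divisors} and~\ref{lem:vertical} show that the divisor of $J_{0}$ on $W$ is pulled back by $\pi_{1}$.
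	Comparing classes gives $e = 0$.
	Hence $U_{w}$ is independent of $w$.
	The Hermitian polynomial $\rho$ therefore has rank at most $N + 1$, and exactly $N + 1$ because $J \neq 0$.

	Write $\rho = \sum_{j=0}^{N} \pm |f_{j}|^{2}$.
	On the real locus, $J$ equals $\pm |\det(\partial f_{j} / \partial z_{k})|^{2}$.
	So $[f_{0} : \dots : f_{N}]$ is a local biholomorphism near $\partial \Omega$, and it takes $\partial \Omega$ into a hyperquadric.
	Strict pseudoconvexity forces exactly one negative sign, say that of $f_{0}$.
	Then $f_{0} \neq 0$ on $\overline{\Omega}$, and $(f_{1} / f_{0}, \dots, f_{N} / f_{0})$ maps $\Omega$ properly to the ball.
	Its Jacobian does not vanish near $\partial \Omega$.
	Since $\C^{N}$ contains no compact analytic hypersurface, the Jacobian does not vanish in $\Omega$.
	The map is thus a covering of the ball, and hence a biholomorphism.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

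Theorem~\ref{thm:fold} and Lemma~\ref{lem:criterion} constrain every algebraic boundary, singular or not.
If (B) or (O) holds, then each component of the Levi degeneracy divisor on which both Legendre maps are generically defined is contracted by one of them.

This constraint alone does not imply sphericity.
Circle bundles over compact Hermitian symmetric spaces of higher rank are algebraic and non-spherical, yet they are obstruction flat~\cite{T18,EXX23} and, in the examples of~\cite{EZ10}, free of the logarithmic term.
A proof for all algebraic domains in $\C^{N}$ must therefore use the ambient space, and must analyze the contracted components.
We have done this only under the hypotheses of Theorems~\ref{thm:ellipsoid}--\ref{thm:circular}.
The next step would be the following case of the Ramadanov conjecture.

\begin{conjecture}
	A bounded strictly pseudoconvex domain in $\C^{N}$ with smooth real algebraic boundary that satisfies \textup{(B)} has spherical boundary.
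\end{conjecture}

We also do not know whether $\beta_{j} \neq 0$ for all $j \geq 1$ when $q \geq 4$.
If so, (B) could be replaced by (B$_{0}$) in Theorems~\ref{thm:nonsingular} and~\ref{thm:circular}.

\end{document}
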